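\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title{On the growth of CAT(0) groups without rank one elements\\ and the torsion in their first homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be an infinite group acting properly and cocompactly on a proper CAT(0) space $X$, with critical exponent $h$. When $X$ is a non-flat manifold, Knieper showed, using the rank rigidity theorem, that the number of orbit points in a ball of radius $R$ is either of order $e^{hR}$ or at least of order $\sqrt R\,e^{hR}$. Does this gap survive in singular spaces, where rank rigidity is only conjectured? We prove that it does. If $\Gamma$ has no rank one element, the lower bound $c\sqrt R\,e^{hR}$ holds at every radius, and the exponent $1/2$ is optimal. No regularity or geodesic completeness is assumed. We also construct, at every radius, a set $F$ containing half of the ball whose product set $FSF^{-1}$ has at most $C|F|^2/\sqrt R$ elements, for any given finite set $S$. As an application, the number of generators of a finite index subgroup, and the logarithm of the torsion in its first homology, are smaller than its index by a power of its injectivity radius. In particular that torsion grows subexponentially along every Farber sequence, as was known for right-angled groups and for higher rank lattices. The proofs use Busemann functions that are bounded above on periodic broken geodesics.
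\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{How fast does a CAT(0) group grow?}

Throughout the paper, $X$ is a proper CAT(0) space and $\Gamma$ is an infinite group acting properly and cocompactly on $X$ by isometries. We fix a point $o\in X$ and a number $D\geq 1$ such that every point of $X$ is at distance at most $D$ from the orbit $\Gamma o$. We write
\[
|\gamma|=d(o,\gamma o),\qquad B(R)=\{\gamma\in\Gamma\mid |\gamma|\leq R\},\qquad N(R)=|B(R)|.
\]
The \textbf{critical exponent} is $h=\limsup_{R\to\infty}\frac1R\log N(R)$. We are interested in the subexponential factor $N(R)e^{-hR}$.

That factor is expected to detect the rank of $X$. An element of $\Gamma$ has \textbf{rank one} if it is hyperbolic and none of its axes bounds a flat half-plane. The present state of knowledge is as follows.

If $\Gamma\backslash X$ is a closed non-flat Riemannian manifold of rank $k$, a theorem of Knieper \cite{Knieper} gives
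\begin{equation}\label{eq:Knieper}
N(R)\asymp R^{(k-1)/2}e^{hR}.
\end{equation}
For $k\geq 2$ this depends on the rank rigidity theorem of Ballmann \cite{Ballmann85} and Burns--Spatzier \cite{BurnsSpatzier}, which reduces the problem to products and symmetric spaces.

If $X$ is arbitrary, and $\Gamma$ contains a rank one element and is not virtually cyclic, then $N(R)\asymp e^{hR}$. Indeed rank one elements are contracting \cite[Theorem~5.4]{BestvinaFujiwara}, and Yang proved that estimate for non-elementary proper cocompact actions with a contracting element \cite[Theorem~B]{Yang}.

If $\Gamma$ contains no rank one element and $X$ is geodesically complete, the conjectures of Ballmann and Buyalo \cite{BallmannBuyalo} predict that $X$ is a product, a symmetric space or a Euclidean building. Some known cases are listed in \S\ref{sec:review}. In general no such structure theorem is available, and hence no formula for the volume of balls.

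Our first result is the lower bound that \eqref{eq:Knieper} suggests in this last case.

\begin{theorem}\label{thm:growth}
If $\Gamma$ contains no rank one element, then for every $R\geq 1$ we have
\[
N(R+2D+6)\;\geq\;\frac{\sqrt R}{3D}\;e^{hR}.
\]
\end{theorem}

The exponent $1/2$ is attained by uniform lattices in symmetric spaces of rank two. Together with Yang's theorem, this extends the gap in \eqref{eq:Knieper} to all CAT(0) groups.

\begin{corollary}\label{cor:gap}
Assume that $\Gamma$ is not virtually cyclic. Then either $N(R)\asymp e^{hR}$, or there is $c>0$ such that $N(R)\geq c\sqrt R\,e^{hR}$ for all $R\geq 1$.
\end{corollary}

The same method gives the higher exponents of \eqref{eq:Knieper} under the usual definition of higher rank.

\begin{theorem}\label{thm:higher}
Let $k\geq 2$. If every geodesic line of $X$ lies in a $k$-dimensional flat, then for every $R\geq 1$ we have
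\[
N(R+2D+6)\;\geq\;\Big(\frac{R}{9(k-1)D^2}\Big)^{(k-1)/2}e^{hR}.
\]
\end{theorem}

Our second main result shows that the factor $\sqrt R$ is also visible in product sets. It does not follow from Theorem~\ref{thm:growth}, since we have no matching upper bound on $N(2R)$.

\begin{theorem}\label{thm:product}
Assume that $\Gamma$ contains no rank one element, and let $S\subset\Gamma$ be finite. There is a constant $C$ such that for every $R\geq D$ there is a set $F\subset B(R)$ with
\[
F\cup F^{-1}=B(R)\qquad\text{and}\qquad |FSF^{-1}|\leq C\,\frac{|F|^2}{\sqrt R}.
\]
\end{theorem}

The ratio $|FSF^{-1}|/|F|^2$ is the subject of Slutsky's criterion for fixed price one \cite{Slutsky1}, which asks only that it tend to zero. Control of torsion requires a rate, and Theorem~\ref{thm:product} provides one at every scale.

Given a finite index subgroup $\Lambda\leq\Gamma$, let $d(\Lambda)$ be its minimal number of generators. Let $\theta_\Lambda(\rho)$ be the proportion of cosets $\Lambda g$ such that $g^{-1}\Lambda g$ contains a non-trivial element of $B(\rho)$. Thus $\theta_\Lambda(\rho)=0$ if $\Lambda$ is normal and meets $B(\rho)$ trivially. A sequence $(\Lambda_n)$ of finite index subgroups is a \textbf{Farber sequence} if $\theta_{\Lambda_n}(\rho)\to0$ for every $\rho$.

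\begin{theorem}\label{thm:torsion}
Assume that $\Gamma$ contains no rank one element. There is a constant $C$ such that for every finite index subgroup $\Lambda\leq\Gamma$ and every $\rho\geq C$, we have
\[
\frac{d(\Lambda)}{[\Gamma:\Lambda]}\leq C\Big(\theta_\Lambda(\rho)+\frac{(\log\rho)^2}{\sqrt\rho}\Big)
\]
and
\[
\frac{\log|H_1(\Lambda,\ZZ)_\tors|}{[\Gamma:\Lambda]}\leq C\Big(\theta_\Lambda(\rho)+\frac{(\log\rho)^2}{\sqrt\rho}\Big)\log\rho .
\]
\end{theorem}

Letting first $n$ and then $\rho$ tend to infinity, we obtain the following.

\begin{corollary}\label{cor:Farber}
If $\Gamma$ contains no rank one element, then every Farber sequence $(\Lambda_n)$ in $\Gamma$ satisfies
\[
\lim_{n\to\infty}\frac{\log|H_1(\Lambda_n,\ZZ)_\tors|}{[\Gamma:\Lambda_n]}=0 .
\]
\end{corollary}

If $\Gamma$ does contain a rank one element, it is virtually cyclic or acylindrically hyperbolic \cite{Sisto,Osin}. So among CAT(0) groups that are not virtually cyclic, exponential growth of torsion in the first homology along a Farber sequence can occur only for acylindrically hyperbolic ones.

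We stress that we do not prove the Ballmann--Buyalo conjectures, and that we obtain only the lower half of \eqref{eq:Knieper}. The other half remains open, and we propose it in the following form.

\begin{conj}
If $h>0$, there is an integer $k\geq1$ such that $N(R)\asymp R^{(k-1)/2}e^{hR}$.
\end{conj}

\subsection{Proof ingredients}

\paragraph*{Busemann functions in place of flats.}
In a Euclidean plane, two discs of radius $R$ whose centres are at distance $2R-1$ overlap in a lens of width about $\sqrt R$. In a symmetric space of rank two, an element of length $2R$ therefore has at least about $\sqrt R$ factorizations into two elements of length $R+O(1)$. Frączyk, Mellick and Wilkens \cite{FMW} discovered and exploited a limiting form of this phenomenon: in higher rank, the cells of the ideal Poisson--Voronoi tessellation have unbounded common borders.

We do not know that a given segment of $X$ lies in a flat. But to produce a wide lens at a point $x$ between $p$ and $q$, it is enough to have one Busemann function whose values at $p$ and $q$ exceed its value at $x$ by at most~$1$ (Lemma~\ref{lem:lens}). An element which is not of rank one has a Busemann function bounded above on its orbits (Lemma~\ref{lem:bounded}). Along a periodic broken geodesic, a wide lens then appears wherever that function is nearly maximal.

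\paragraph*{Closing up long geodesics.}
For Theorem~\ref{thm:growth}, we cut a very long geodesic into a bounded number of blocks, each of which can be repeated periodically. This is a finite version of the recurrence argument that produces periodic rank one geodesics in \cite[\S III.3]{BallmannBook}. By convexity, a Busemann function is nearly constant on most subsegments of length $R$ of each block. Hence a long element has many factorizations into pieces of length $R+O(1)$, and so there must be many such pieces.

\paragraph*{Choosing half of the ball.}
For Theorem~\ref{thm:product}, we record in a directed graph on $B(R)$ the products for which no suitable Busemann function exists. A cycle in that graph would give a rank one element. Inversion reverses the arrows, so the argument of Aspvall, Plass and Tarjan for $2$-satisfiability \cite{APT} selects a half of the ball that avoids all those products.

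\paragraph*{Sparse covers.}
The passage from Theorem~\ref{thm:product} to Theorem~\ref{thm:torsion} is not new. It combines Slutsky's random covering method \cite{Slutsky1,Slutsky2} with the torsion estimate for rewirings of Ab\'ert, Gelander and Nikolov \cite{AGN}. We give a complete proof in the form we need.

\subsection{A review of groups without rank one elements}\label{sec:review}

The known examples, and the earlier results closest to ours, are the following.

\begin{itemize}
\item A proper cocompact action on a symmetric space or Euclidean building of rank at least two, or on a product of two unbounded spaces, has no rank one element. Converse statements are known for manifolds \cite{Ballmann85,BurnsSpatzier}, for two-dimensional complexes \cite{BallmannBrin}, for cube complexes \cite{CapraceSageev}, and for higher rank spaces with a periodic Morse flat \cite{Stadler}, each under its own completeness assumptions.

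\item Ab\'ert, Gelander and Nikolov \cite{AGN} proved that rank gradient and first homology torsion growth vanish for finitely presented right-angled groups. These are groups generated by a list of infinite order elements in which consecutive ones commute.

\item For lattices in higher rank semisimple Lie groups, Frączyk \cite{Fraczyk} proved the vanishing of first mod~$2$ homology growth. Frączyk, Mellick and Wilkens \cite{FMW} proved the vanishing of rank gradient, for these groups and for products of trees.

\item Slutsky \cite{Slutsky1} verified his criterion for higher rank groups over local fields and for affine buildings. In \cite{Slutsky2} he proved the vanishing of first homology torsion growth for cocompact higher rank lattices. The explicit volume formulas used in \cite{Slutsky1} give the saving $R^{-(k-1)}$ in rank $k$, for suitable polyhedral balls.
\end{itemize}

For those lattices our estimates are thus not new, and better ones are available. The point of Theorems~\ref{thm:growth}, \ref{thm:product} and~\ref{thm:torsion} is that they need no information on $X$ and no commuting elements in $\Gamma$.

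\subsection{Structure of the paper}

In \S\ref{sec:busemann} we collect the geometric lemmas. The two growth estimates are proved in \S\ref{sec:growth}, and the product set estimate in \S\ref{sec:product}. These two sections can be read independently. In \S\ref{sec:torsion} we deduce Theorem~\ref{thm:torsion}. The covering argument needed there is valid for every finitely presented group, and is placed in Appendix~\ref{app:cover}.

\section{CAT(0) groups and their Busemann functions}\label{sec:busemann}

We first explain how the absence of rank one elements will be used, and then estimate the intersection of two balls. Our reference for CAT(0) geometry is \cite{BH}.

\subsection{Busemann functions}

A \textbf{Busemann function} is a function $b\colon X\to\RR$ such that, for some geodesic ray $r$,
\begin{equation}\label{eq:busemann}
b(p)-b(r(0))=\lim_{t\to\infty}\big(d(p,r(t))-t\big)\qquad\text{for all }p\in X.
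\end{equation}
Such functions exist because $X$ is proper and unbounded. They are convex and $1$-Lipschitz. If $b$ is one, so is $b\circ g$ for every $g\in\Gamma$. Given $b$, the ray $r$ in \eqref{eq:busemann} may be chosen to start at any prescribed point. See \cite[Chapter~II.8]{BH} for these facts.

\begin{lemma}\label{lem:bounded}
If $g\in\Gamma$ is not of rank one, there is a Busemann function which is bounded above on every $\langle g\rangle$-orbit in $X$.
\end{lemma}

\begin{proof}
Since the action is proper and cocompact, $g$ is elliptic or hyperbolic \cite[Proposition~II.6.10]{BH}. If $g$ is elliptic, its orbits are bounded and any Busemann function will do. Otherwise $g$ has an axis $\ell$ bounding a flat half-plane. Let $r$ be a ray of that half-plane perpendicular to $\ell$. Its Busemann function is constant on $\ell$, and every $\langle g\rangle$-orbit stays at bounded distance from $\ell$.
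\end{proof}

\begin{lemma}\label{lem:ineq}
Let $b$ and $r$ be as in \eqref{eq:busemann}, and set $x=r(0)$. For all $p\in X$ and $t\geq0$ we have
\[
d(p,r(t))^2\leq d(p,x)^2+t^2+2t\,\big(b(p)-b(x)\big).
\]
\end{lemma}

\begin{proof}
By the CAT(0) inequality, the function $f(t)=d(p,r(t))^2-t^2$ is convex. Hence $(f(t)-f(0))/t$ is non-decreasing. By \eqref{eq:busemann} its limit at infinity is $2(b(p)-b(x))$.
\end{proof}

\subsection{Lenses}

For $p,q\in X$ and $L\geq 0$, the \textbf{lens} $I(p,q;L)$ is the set of $g\in\Gamma$ such that $d(p,go)\leq L$ and $d(q,go)\leq L$.

\begin{lemma}\label{lem:lens}
Let $L\geq 1/2$, and let $p,q,x\in X$ satisfy $d(p,x)\leq L$ and $d(q,x)\leq L$. Assume that some Busemann function $b$ satisfies $b(p)\leq b(x)+1$ and $b(q)\leq b(x)+1$. Then
\[
|I(p,q;L+D+3)|\geq\frac{\sqrt{2L}}{3D}.
\]
\end{lemma}

\begin{proof}
Let $r$ be the ray associated with $b$ that starts at $x$. Set $T=\sqrt{2L}\geq1$. For $0\leq t\leq T$, Lemma~\ref{lem:ineq} gives
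\[
d(p,r(t))^2\leq L^2+T^2+2T\leq L^2+6L\leq (L+3)^2,
\]
and the same holds for $q$. The interval $[0,T]$ contains at least $T/3D$ multiples of $3D$. For each such multiple $t$, choose $g_t\in\Gamma$ with $d(g_to,r(t))\leq D$. These elements are pairwise distinct and lie in the lens.
\end{proof}

We also need the following standard comparison.

\begin{lemma}\label{lem:submult}
For $R\geq D$ and $a\geq0$ we have $N(R+a)\leq N(R)\,N(a+2D)$.
\end{lemma}

\begin{proof}
Let $|\gamma|\leq R+a$, and let $x$ be the point of $[o,\gamma o]$ at distance $\min(|\gamma|,R-D)$ from $o$. Choose $g$ with $d(go,x)\leq D$. Then $|g|\leq R$ and $|g^{-1}\gamma|\leq a+2D$.
\end{proof}

\section{Growth of orbits}\label{sec:growth}

Fix $R\geq1$ for the whole section. The \textbf{windows} of a unit speed geodesic segment $c\colon[0,nR]\to X$ are its $n$ subsegments $c([(s-1)R,sR])$, for $s=1,\dots,n$. We say that a property holds for \textbf{almost all windows} if for every $\eps>0$ there is a constant $A$ such that, on every geodesic segment of length $nR$ and for every $n$, it fails for at most $\eps n+A$ windows.

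We show in \S\ref{sec:level} that almost all windows carry a nearly constant Busemann function. In \S\ref{sec:count} we convert wide lenses into growth. The two steps are combined in \S\ref{sec:proofs}.

\subsection{Existence of level windows}\label{sec:level}

A window is \textbf{level} if some Busemann function has oscillation at most $1$ on it.

\begin{proposition}\label{prop:level}
If $\Gamma$ contains no rank one element, then almost all windows are level.
\end{proposition}

The main point is the following lemma, after which the proposition is a matter of bookkeeping.

\begin{lemma}\label{lem:block}
Assume that $\Gamma$ contains no rank one element. Let $W>0$, let $c\colon[0,nW]\to X$ be a geodesic segment, and choose $g_0,\dots,g_n\in\Gamma$ with $d(g_lo,c(lW))\leq D$ for all $l$. Let $1\leq i<j\leq n$ be such that $g_{i-1}^{-1}g_i=g_{j-1}^{-1}g_j$.

Then there is a Busemann function $b$ such that the total variation of $b\circ c$ on $[iW,jW]$ is at most $13D(j-i)$.
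\end{lemma}

\begin{proof}
Set $x_l=g_lo$ and $g=g_jg_i^{-1}$. The hypothesis gives $gx_i=x_j$ and $gx_{i-1}=x_{j-1}$. By Lemma~\ref{lem:bounded} there is a Busemann function $b$ bounded above on $\langle g\rangle x_i$. Composing $b$ with a power of $g$, we may assume that $u=b(x_i)$ is within $1$ of the supremum. In particular
\[
b(x_j)\leq u+1\qquad\text{and}\qquad b(g^{-1}x_i)\leq u+1.
\]
The convex function $\varphi=b\circ c$ therefore satisfies
\begin{equation}\label{eq:ends}
\varphi(iW)\geq u-D\qquad\text{and}\qquad\varphi(jW)\leq u+1+D.
\end{equation}

Now consider the convex function $\psi(t)=b(g^{-1}c(t))$. The points $g^{-1}c(iW)$ and $g^{-1}c(jW)$ are within $D$ of $g^{-1}x_i$ and $x_i$ respectively. Hence $\psi\leq u+1+D$ at both ends of $[iW,jW]$, and so on that whole interval. The points $g^{-1}c((j-1)W)$ and $c((i-1)W)$ are both within $D$ of $x_{i-1}$. It follows that
\[
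\varphi((i-1)W)\leq\psi((j-1)W)+2D\leq u+1+3D.
\]
With \eqref{eq:ends}, this gives $\varphi(iW)-\varphi((i-1)W)\geq-(1+4D)$. By convexity, all slopes of $\varphi$ on $[iW,jW]$ are at least $-(1+4D)/W$.

The negative variation of $\varphi$ on $[iW,jW]$ is thus at most $(1+4D)(j-i)$. Its net increment there is at most $1+2D$, by \eqref{eq:ends}. So its total variation is at most
\[
1+2D+2(1+4D)(j-i)\leq 13D(j-i).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:level}]
Given $\eps>0$, choose an integer $m\geq 13D/\eps$ and set $W=mR$. Let $c\colon[0,nR]\to X$ be a geodesic segment and let $n'=\lfloor n/m\rfloor$. Choose $g_0,\dots,g_{n'}$ with $d(g_lo,c(lW))\leq D$. The elements $a_l=g_{l-1}^{-1}g_l$, for $1\leq l\leq n'$, belong to the finite set $B(W+2D)$.

Put $i_1=1$. Given $i_s\leq n'$, let $j_s$ be the largest index with $a_{j_s}=a_{i_s}$, and put $i_{s+1}=j_s+1$. The elements $a_{i_s}$ are pairwise distinct, so the process stops after at most $N(W+2D)$ steps. The intervals $[i_sW,j_sW]$ cover $[0,nR]$, except for the intervals $[(i_s-1)W,i_sW]$ and a final interval shorter than $W$. These exceptional intervals contain at most $A=m\big(N(W+2D)+1\big)$ windows.

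By Lemma~\ref{lem:block}, at most $13D(j_s-i_s)$ of the windows in $[i_sW,j_sW]$ fail to be level. The sum of these numbers is at most $13Dn'\leq\eps n$.
\end{proof}

\subsection{Counting factorizations}\label{sec:count}

\begin{proposition}\label{prop:count}
Let $\kappa>0$ and $L=R/2+D+3$. If almost all windows $[p,q]$ satisfy $|I(p,q;L)|\geq\kappa$, then
\[
N(R+2D+6)\geq\kappa\,e^{hR}.
\]
\end{proposition}

\begin{proof}
The lens of every window is non-empty, since its midpoint is within $D$ of $\Gamma o$. We may therefore assume that $\kappa\geq1$.

Let $\Sigma_n=\{\gamma\in\Gamma\mid nR\leq|\gamma|<(n+1)R\}$. We have
\begin{equation}\label{eq:annuli}
\limsup_{n\to\infty}|\Sigma_n|^{1/n}\geq e^{hR}.
\end{equation}
If $h>0$, this follows from the definition of $h$. If $h=0$, it holds because infinitely many $\Sigma_n$ are non-empty.

Fix $\eps>0$ and let $A$ be the corresponding constant. For $\gamma\in\Sigma_n$, let $p_s$ be the point of $[o,\gamma o]$ at distance $sR$ from $o$. Choose
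\[
g_s\in I(p_{s-1},p_s;L)\qquad\text{for }s=1,\dots,n,
\]
and put $g_0=1$ and $g_{n+1}=\gamma$. By hypothesis there are at least $\kappa^{(1-\eps)n-A}$ such choices.

Set $a_s=g_{s-1}^{-1}g_s$. For $1\leq s\leq n$, both $g_{s-1}o$ and $g_so$ are within $L$ of $p_{s-1}$, so that $|a_s|\leq2L$. Similarly $|a_{n+1}|\leq L+R$. The tuple $(a_1,\dots,a_{n+1})$ determines $\gamma$ and all the $g_s$. Hence
\[
|\Sigma_n|\;\kappa^{(1-\eps)n-A}\leq N(2L)^n\,N(L+R).
\]
Taking $n$-th roots and using \eqref{eq:annuli}, we get $\kappa^{1-\eps}e^{hR}\leq N(2L)$. Since $2L=R+2D+6$ and $\eps$ is arbitrary, the result follows.
\end{proof}

\subsection{Proofs of the growth estimates}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $[p,q]$ be a level window. Lemma~\ref{lem:lens}, applied to its midpoint with $R/2$ in place of $L$, gives $|I(p,q;R/2+D+3)|\geq\sqrt R/3D$. By Proposition~\ref{prop:level} this holds for almost all windows, and Proposition~\ref{prop:count} applies.
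\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
If $\Gamma$ contains a rank one element, the first alternative holds by \cite{BestvinaFujiwara,Yang}, as recalled in the introduction. Otherwise Theorem~\ref{thm:growth} gives the second alternative for $R\geq 2D+7$. We cover the remaining values of $R$ by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
We claim that there is $A$ with the following property. If a window $[p,q]$ of a geodesic segment has at least $A$ windows on each side, then some geodesic line $\ell$ satisfies $d(p,\ell(-R/2))\leq1$ and $d(q,\ell(R/2))\leq1$.

Suppose not, and take a counterexample for each $A$. Translating by $\Gamma$, we may assume that the midpoints of the offending windows are within $D$ of $o$. Parametrize the segments so that these midpoints are reached at time $0$. As $X$ is proper, a subsequence converges uniformly on compact sets to a geodesic line. This is a contradiction, and the claim follows.

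Let $[p,q]$ and $\ell$ be as in the claim. Identify a $k$-flat containing $\ell$ with $\RR\times\RR^{k-1}$, so that $\ell(t)=(t,0)$. Consider the points $(0,v)$ such that every coordinate of $v$ is a multiple of $3D$ in $[0,\sqrt{R/(k-1)}]$. There are at least
\[
\kappa=\Big(\frac{R}{9(k-1)D^2}\Big)^{(k-1)/2}
\]
of them, and they are $3D$-separated. Each is within $\sqrt{R^2/4+R}\leq R/2+1$ of $\ell(\pm R/2)$, hence within $R/2+2$ of $p$ and $q$. Approximating them by orbit points, we get $|I(p,q;R/2+D+3)|\geq\kappa$. This holds for all but $2A$ windows of any segment, so Proposition~\ref{prop:count} applies.
\end{proof}

\section{Product sets}\label{sec:product}

We now turn to Theorem~\ref{thm:product}. In this section $\Gamma$ has no rank one element and $R\geq D$. Enlarging $S$, we assume that it is non-empty and symmetric, and we set $\sigma=\max_{s\in S}|s|$. The set $F$ is constructed in \S\ref{sec:graph}, and its product set is estimated in \S\ref{sec:productproof}.

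\subsection{An acyclic graph on the ball}\label{sec:graph}

\begin{definition}
A triple $(\alpha,s,\beta)\in B(R)\times S\times B(R)$ is \textbf{level} if some Busemann function $b$ satisfies
\[
\max\{b(\alpha^{-1}o),\,b(s\beta o)\}\leq\max\{b(o),\,b(so)\}+1 .
\]
\end{definition}

\begin{proposition}\label{prop:half}
There is a set $F\subset B(R)$ such that $F\cup F^{-1}=B(R)$ and $(\alpha,s,\beta^{-1})$ is level for all $\alpha,\beta\in F$ and $s\in S$.
\end{proposition}

We introduce a directed graph with vertex set $B(R)$. It has an arrow $\alpha\to\beta$ whenever there is $s\in S$ such that $(\alpha,s,\beta)$ is not level. Loops are not excluded by the definition.

\begin{lemma}\label{lem:skew}
If $\alpha\to\beta$, then $\beta^{-1}\to\alpha^{-1}$.
\end{lemma}

\begin{proof}
Suppose that $(\beta^{-1},s^{-1},\alpha^{-1})$ is level, with Busemann function $b$. Then $b\circ s^{-1}$ shows that $(\alpha,s,\beta)$ is level.
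\end{proof}

\begin{lemma}\label{lem:acyclic}
The graph has no directed cycle.
\end{lemma}

\begin{proof}
A directed cycle of length $k\geq1$ gives $k$-periodic sequences $(\alpha_i)_{i\in\ZZ}$ in $B(R)$ and $(s_i)_{i\in\ZZ}$ in $S$ such that no triple $(\alpha_i,s_i,\alpha_{i+1})$ is level. Define $u_i,v_i\in\Gamma$ for all $i\in\ZZ$ by
\[
u_0=1,\qquad v_i=u_is_i,\qquad u_{i+1}=v_i\alpha_{i+1}.
\]
Setting $g=u_k$, we have $u_{i+k}=gu_i$ and $v_{i+k}=gv_i$ by periodicity. So the points $u_io$ and $v_io$ lie in finitely many $\langle g\rangle$-orbits. By Lemma~\ref{lem:bounded}, some Busemann function $b$ is bounded above on all of them.

Choose $i$ such that $\max\{b(u_io),b(v_io)\}$ is within $1$ of the supremum of $b$ over these points. Then
\[
\max\{b(v_{i-1}o),\,b(u_{i+1}o)\}\leq\max\{b(u_io),\,b(v_io)\}+1 .
\]
We have $v_{i-1}=u_i\alpha_i^{-1}$ and $u_{i+1}=u_is_i\alpha_{i+1}$. Hence the Busemann function $b\circ u_i$ shows that $(\alpha_i,s_i,\alpha_{i+1})$ is level, a contradiction.
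\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
Let $f_0(\alpha)$ be the maximal length of a directed path ending at $\alpha$. It is finite by Lemma~\ref{lem:acyclic}, and it increases strictly along arrows. By Lemma~\ref{lem:skew}, the function $f(\alpha)=f_0(\alpha)-f_0(\alpha^{-1})$ also increases strictly along arrows. It satisfies $f(\alpha^{-1})=-f(\alpha)$.

Put $F=\{\alpha\in B(R)\mid f(\alpha)\geq0\}$, so that $F\cup F^{-1}=B(R)$. For $\alpha,\beta\in F$ we have $f(\alpha)\geq0\geq f(\beta^{-1})$. Hence there is no arrow $\alpha\to\beta^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:product}}\label{sec:productproof}

Let $F$ be given by Proposition~\ref{prop:half}, and set $R'=R+\sigma+D+3$. Let $\gamma=\alpha s\beta^{-1}$, with $\alpha,\beta\in F$ and $s\in S$, and put $p=\alpha^{-1}o$ and $q=s\beta^{-1}o$.

Since $(\alpha,s,\beta^{-1})$ is level, there are a Busemann function $b$ and a point $x\in\{o,so\}$ with $b(p),b(q)\leq b(x)+1$. Both $p$ and $q$ are within $R+\sigma$ of $x$. Lemma~\ref{lem:lens} gives $|I(p,q;R')|\geq\sqrt R/3D$. Each $g$ in that lens yields a factorization
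\[
\gamma=(\alpha g)\,(g^{-1}s\beta^{-1}),
\]
whose factors have lengths $d(p,go)\leq R'$ and $d(go,q)\leq R'$. Distinct elements $g$ give distinct factorizations.

Thus every element of $FSF^{-1}$ has at least $\sqrt R/3D$ preimages under the multiplication map $B(R')\times B(R')\to\Gamma$. Using Lemma~\ref{lem:submult} and $N(R)\leq2|F|$, we conclude that
\[
|FSF^{-1}|\leq\frac{3D}{\sqrt R}\,N(R')^2\leq 12D\,N(\sigma+3D+3)^2\;\frac{|F|^2}{\sqrt R}.
\]
This proves the theorem.\qed

\section{Generators and torsion of finite index subgroups}\label{sec:torsion}

It remains to feed the sets just constructed into Theorem~\ref{thm:cover} of the appendix.

\begin{proof}[Proof of Theorem~\ref{thm:torsion}]
The group $\Gamma$ is finitely presented \cite[Theorem~III.$\Gamma$.1.1]{BH}. Fix a finite presentation on a symmetric generating set $S$ containing $1$, and put $\sigma=\max_{s\in S}|s|$. By the \v{S}varc--Milnor lemma \cite[Proposition~I.8.19]{BH}, there is $C_1\geq1$ such that, for $\rho\geq1$, all relators and all elements of $B(\rho)$ have word length at most $C_1\rho$.

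Let $\rho\geq\max\{3,\,2\sigma,\,4D\}$ and $R=\rho/4$. Let $F\subset B(R)$ be given by Theorem~\ref{thm:product}. Then
\[
FSF^{-1}\subset B(2R+\sigma)\subset B(\rho)\qquad\text{and}\qquad\frac{|FSF^{-1}|}{|F|^2}\leq\frac{C_2}{\sqrt\rho},
\]
where $C_2$ does not depend on $\rho$. We apply Theorem~\ref{thm:cover} with $K=\log\rho$ and $L=C_1\rho$. The number $E$ defined there satisfies
\[
E\leq 4|S|\,[\Gamma:\Lambda]\Big(\theta_\Lambda(\rho)+\frac1{\sqrt\rho}+C_2\frac{(\log\rho)^2}{\sqrt\rho}\Big).
\]
The inequalities $d(\Lambda)\leq E$ and $\log|H_1(\Lambda,\ZZ)_\tors|\leq E\log(C_1\rho)$ give the two required bounds.
\end{proof}

\appendix

\section{Sparse covers of coset spaces}\label{app:cover}

The result below involves no geometry. As explained in the introduction, the method comes from \cite{Slutsky1,Slutsky2} and \cite{AGN}.

\begin{theorem}\label{thm:cover}
Let $G$ be a group with a finite presentation on a symmetric generating set $S$ containing $1$. Let $F\subset G$ be finite and non-empty, and set $P=FSF^{-1}$ and $\delta=|P|/|F|^2$. Let $L\geq1$ bound the lengths of the relators and the word lengths of the elements of $F$.

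Let $\Lambda\leq G$ have finite index $n$, and let $\theta$ be the proportion of cosets $\Lambda g$ such that $g^{-1}\Lambda g$ contains a non-trivial element of $P$. For $K\geq1$, put
\[
E=4|S|\,n\,\big(\theta+e^{-K/2}+K^2\delta\big).
\]
Then $d(\Lambda)\leq E$ and $|H_1(\Lambda,\ZZ)_\tors|\leq L^E$.
\end{theorem}

Let $V=\Lambda\backslash G$, with the right action of $G$. A \textbf{marking} consists of a subset $T\subset V$ and maps $z\colon V\to T$ and $\alpha\colon V\to F\cup\{1\}$ such that $v=z(v)\alpha(v)$ for all $v\in V$, and $\alpha(v)=1$ for $v\in T$. Given a marking, define
\[
\psi\colon V\times S\to T\times G,\qquad\psi(v,s)=\big(z(v),\;\alpha(v)\,s\,\alpha(vs)^{-1}\big),
\]
and let $\mathcal E$ be the image of $\psi$. Note that if $\psi(v,s)=(z,\gamma)$, then $z\gamma=z(vs)$.

\begin{lemma}\label{lem:marking}
There is a marking with $|\mathcal E|\leq E$.
\end{lemma}

\begin{proof}
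We have $|P|\geq|F|$, so $\delta\geq1/|F|$. If $K>|F|$, then $K^2\delta\geq 1$ and the marking with $T=V$ will do. Assume now that $\pi=K/|F|\leq1$, and note that $\pi\leq K\delta$.

Let $V_0$ be the set of points of $V$ fixed by no non-trivial element of $P$, so that $|V\setminus V_0|=\theta n$. Form a random subset $Z\subset V_0$ by including each point independently with probability~$\pi$. Let $U=V\setminus ZF$ and $T=Z\cup U$. For $v\notin T$, choose a factorization $v=z(v)\alpha(v)$ with $z(v)\in Z$ and $\alpha(v)\in F$. This defines a marking.

We first estimate $|U|$. Let $m(v)$ be the number of $\alpha\in F$ with $v\alpha^{-1}\in V_0$. These $m(v)$ points are distinct: if $z=v\alpha^{-1}=v\beta^{-1}\in V_0$, then $\alpha\beta^{-1}\in P$ fixes $z$, so $\alpha=\beta$. Hence $v\in U$ with probability $(1-\pi)^{m(v)}$. Moreover $\sum_v(|F|-m(v))=\theta n|F|$, so at most $2\theta n$ points satisfy $m(v)<|F|/2$. It follows that the expectation of $|T|$ is at most
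\[
n\,(\pi+2\theta+e^{-K/2}).
\]

At most $2|S||T|$ pairs $(v,s)$ have $v\in T$ or $vs\in T$. For every other pair, $\psi(v,s)$ is an element $(z,\gamma)$ of $Z\times P$ with $z\gamma\in Z$. If $z\in V_0$ and $\gamma\in P\setminus\{1\}$, then $z\gamma\neq z$. So the expected number of such elements is at most
\[
n\,(\pi+\pi^2|P|)\leq 2nK^2\delta .
\]
The expectation of $|\mathcal E|$ is therefore at most
\[
2|S|\,n\,(K^2\delta+2\theta+e^{-K/2})+2nK^2\delta\leq E.\qedhere
\]
\end{proof}

The next estimate is well known.

\begin{lemma}\label{lem:Hadamard}
Let $M\leq\ZZ^e$ be generated by vectors of $\ell^1$-norm at most $L$, where $L\geq1$. Then the torsion subgroup of $\ZZ^e/M$ has order at most $L^e$.
\end{lemma}

\begin{proof}
Choose a maximal linearly independent family among the generators. Let $r\leq e$ be its cardinality and $M_0$ the subgroup it generates. Then $M_0$ and $M$ have the same saturation $\overline M$ in $\ZZ^e$. The torsion subgroup $\overline M/M$ is a quotient of $\overline M/M_0$. The order of the latter divides every $r\times r$ minor of the chosen family. Some minor is non-zero, and it has absolute value at most $L^r$ by Hadamard's inequality.
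\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Fix a marking given by Lemma~\ref{lem:marking}.

Choose a representative $t_z\in G$ of each coset $z\in T$, and put $t_v=t_{z(v)}\alpha(v)$ for all $v\in V$. By Schreier's lemma, $\Lambda$ is generated by the elements $t_v\,s\,t_{vs}^{-1}$ with $(v,s)\in V\times S$. If $\psi(v,s)=(z,\gamma)$, that element equals $t_z\,\gamma\,t_{z\gamma}^{-1}$. Hence $d(\Lambda)\leq|\mathcal E|\leq E$.

Next let $Y$ be the cover of the presentation complex of $G$ with fundamental group $\Lambda$. Its vertex set is $V$ and its edge set is $V\times S$. Let $C_*$ be its cellular chain complex, and put $Q=C_1/\partial C_2$. The kernel of $\partial\colon Q\to C_0$ is $H_1(\Lambda,\ZZ)$, and $C_0$ is torsion-free. So $Q$ and $H_1(\Lambda,\ZZ)$ have the same torsion subgroup.

For $v\notin T$, let $p_v\in C_1$ be the chain of an edge path of length at most $L$ from $z(v)$ to $v$ whose label represents $\alpha(v)$. For $v\in T$, put $p_v=0$. Let $Q_0\leq Q$ be generated by the classes of the $p_v$. The boundaries $\partial p_v=v-z(v)$, for $v\notin T$, are linearly independent, so $Q_0$ is free. Composing $\partial\colon Q\to C_0$ with the map $v\mapsto[p_v]$ gives a retraction of $Q$ onto $Q_0$. Thus $Q\cong Q_0\oplus Q/Q_0$, and it suffices to bound the torsion of $Q/Q_0$.

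In $Q/Q_0$, the edge $(v,s)$ has the same class as $p_v+(v,s)-p_{vs}$. If $\psi(v,s)=(z,\gamma)$, this is the chain of a path starting at $z$ whose label represents $\gamma$. Any two such paths are homotopic relative to their endpoints. Hence the class of $(v,s)$ in $Q/Q_0$ depends only on $\psi(v,s)$.

It follows that $Q/Q_0$ is the quotient of $\ZZ^{\mathcal E}$ by the images under $\psi$ of the boundaries of the $2$-cells and of the chains $p_v$. All these vectors have $\ell^1$-norm at most $L$. By Lemma~\ref{lem:Hadamard}, the torsion subgroup has order at most $L^{|\mathcal E|}\leq L^E$.
\end{proof}

\end{document}
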